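\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{parskip,amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\dG}{\mathrm{d}\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{Sound, heat and competition interfaces:\\ KPZ and L\'evy peaks at fixed coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
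\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\begin{abstract}
We study two coupled stochastic conservation laws in one dimension, a sound mode and a heat mode. With all coefficients fixed, we prove that the two-point function of sound converges to the law of the stationary competition interface of the directed landscape. The two-point function of heat converges to a maximally skew $5/3$-stable law, whose scale is given by the variance of that interface. These are the limits predicted by nonlinear fluctuating hydrodynamics. We require the noise to have a long range part, which may be arbitrarily weak and which disappears from both limits.
\end{abstract}

\section{Introduction}

Drop a little extra mass into a one-dimensional medium in equilibrium, and watch where it goes. If mass is the only conserved quantity, the disturbance stays in one piece. In tasep it is the second class particle. Rahman and Vir\'ag \cite{RV} proved that its scaling limit is a competition interface of the directed landscape \cite{DOV}, and they asked how universal this limit is.

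Most media conserve more than one quantity. The disturbance then splits into pieces with different velocities, and each piece travels through the fluctuations of the others. Does the competition interface still describe them?

Nonlinear fluctuating hydrodynamics \cite{vB,Sp,SS} predicts that it describes a piece whose current has a quadratic self-interaction, called \emph{sound}. A piece without self-interaction, called \emph{heat}, should be spread by the sound into a $5/3$-stable law. This is the accepted explanation for the failure of Fourier's law in one dimension. We prove both predictions for the following system.

Fix real numbers $c\ne0$, $\gamma\neq0$, $\nu>0$ and $\eta>0$, and consider the Fourier multipliers
\[
e_u(k)=k^2+\nu|k|^{3/2+\eta},\qquad e_\theta(k)=k^2+\nu|k|^{5/3+\eta}.
\]
Let $\varphi$ be a real, even, smooth multiplier supported in $[-1,1]$ with $\varphi(0)=1$, and write $\tilde f=\varphi f$. On the ring $\T=\R/M\Z$, let $u$ and $\theta$ solve
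\begin{equation}\label{eq:model}
\begin{aligned}
\partial_tu&=\partial_x\big(u^2+2\gamma\,\varphi(\tilde u\tilde\theta)\big)-e_uu+\sqrt{2e_u}\,\xi_1,\\
\partial_t\theta&=\partial_x\big(-c\theta+\gamma\,\varphi(\tilde u^2)\big)-e_\theta\theta+\sqrt{2e_\theta}\,\xi_2,
\end{aligned}
\end{equation}
where $\xi_1,\xi_2$ are independent space-time white noises. We take the stationary solution, for which $u$ and $\theta$ at a fixed time are independent white noises with zero spatial mean. It is defined as a Galerkin limit in \S\ref{sec:res}.

Put $\hat u(k)=M^{-1/2}\int e^{-ikx}u\,dx$, and let
\[
C_u(k,t)=\Ex\big[\hat u(k,t)\overline{\hat u(k,0)}\big],\qquad C_\theta(k,t)=\Ex\big[\hat\theta(k,t)\overline{\hat\theta(k,0)}\big].
\]
These are the Fourier transforms of the mean response to a small local addition of sound or heat.

Let $I(t)$ be the competition interface from the origin for the stationary Brownian initial condition of the directed landscape. The density of $I(1)$ is the Pr\"ahofer--Spohn function $f_{\rm KPZ}$, see \cite{PS,RV}. Put $m_2=\Ex I(1)^2\approx0.5105$.

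\begin{thm}[Sound and heat peaks]\label{thm:main}
There is an absolute constant $\eta_0>0$ with the following property. Fix $c,\gamma,\nu,\varphi$ as above and $0<\eta\le\eta_0$. Let $M=n^2$, and let $k_n\in\frac{2\pi}M\Z$ satisfy $nk_n\to q\ne0$. Then, locally uniformly in $t\ge0$,
\begin{align}
C_u(k_n,n^{3/2}t)&\to\Ex\exp\big(-iq\,I(2\sqrt2\,t)\big),\label{eq:sound}\\
e^{ick_nn^{5/3}t}\,C_\theta(k_n,n^{5/3}t)&\to\exp\Big(-2m_2\Gamma(\tfrac73)\,\frac{\gamma^2}{|c|^{1/3}}\,|q|^{5/3}e^{i\frac\pi6\operatorname{sgn}(cq)}\,t\Big).\label{eq:heat}
\end{align}
\end{thm}

The right side of \eqref{eq:heat} is the Fourier transform of a maximally skew $5/3$-stable law. Its heavy tail points towards the sound peak. The ring is much longer than the distance travelled by either mode, and no coefficient of \eqref{eq:model} depends on $n$.

Neither limit depends on $\nu$ or $\eta$. The long range terms act at rates $n^{-3/2-\eta}$ and $n^{-5/3-\eta}$, too slowly to be seen. They are nevertheless needed for the a priori bounds of Section \ref{sec:heat}. \emph{We do not prove the theorem for purely short range noise, $\nu=0$.}

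\subsection{Nonlinear fluctuating hydrodynamics}

The KPZ sound peak and the L\'evy heat peak were predicted by van Beijeren \cite{vB} and Spohn \cite{Sp}. The claim that sound ignores the other modes is the decoupling hypothesis, see also Ferrari, Sasamoto and Spohn \cite{FSS}. Systems with two conservation laws were classified by Spohn and Stoltz \cite{SS} and by Popkov, Schmidt and Sch\"utz \cite{PSS}. The currents in \eqref{eq:model} are the simplest ones in their (KPZ, $5/3$-L\'evy) class. The mode coupling approximation gives \eqref{eq:heat} with $\int f_{\rm KPZ}^2\approx0.390$ in place of $8m_2/9\approx0.454$. The idea of taking the amplitude from the exact KPZ current correlation goes back to \cite{vB}.

Rigorous stable limits are known for harmonic chains with conservative noise, where the correlations obey closed equations. See Jara, Komorowski and Olla \cite{JKO} and Bernardin, Gon\c calves and Jara \cite{BGJ}. Saito, Sasada and Suda \cite{SSS} found the index $5/3$ in such a chain, produced by a magnetic field. Nonlinear systems with several conservation laws have been treated at weak asymmetry, see \cite{ABGS,BFS}, and \cite{CCGO} for long jumps. Da Cunha and Sasada \cite{DS} recently noted that a rigorous derivation of the $5/3$-L\'evy mode from coupled conservation laws is open. We know of no earlier derivation of it from a KPZ mode at fixed coupling.

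\subsection{Why small scales are forgotten}

The system \eqref{eq:model} has no comparison principle and no known exact formulas. We compare it with the stochastic Burgers equation through their common invariant measure, in the spirit of Quastel and Valk\'o \cite{QV} and Quastel and Sarkar \cite{QS}. The natural bound on the difference is of order one, and some cancellation must be found.

It comes from geometry. The future depends on a height function near points where geodesics start, and these are peaks. The past depends on it near valleys. A local change of the dynamics cannot connect the two. So its effect vanishes to first order, and the error is \emph{squared} on passing to a larger scale. Analytic continuation then removes the need for the change to be small. Sections \ref{sec:burgers} and \ref{sec:small} carry this out when heat is resampled at a slow rate.

\subsection{Why heat does not come back}

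Long waves of heat live longer than sound of the same wavelength, so they could store information and return it later. Section \ref{sec:heat} shows that sound emits very few of them. Because $c\neq0$, a long heat wave can be created efficiently only with the help of a slightly shorter one, which must first be created and then removed. This gives a second squaring inequality, and it allows us to turn off the resampling.

\section{Quanta and polymers}

Throughout, $M$ is large and $C$ denotes constants independent of $M$. Put
\[
K=\exp\big((\log M)^{1/4}\big),\qquad\mu_0=M^{-7/8}.
\]
We write $X\lesssim Y$ for $X\le K^CY$. A quantity is \textbf{negligible} if it is at most $\exp(-(\log M)^3/C)$.

\subsection{The generator}

We use the Fock space description of \cite{LQSY,GP2}. Wave numbers are the nonzero elements of $\frac{2\pi}M\Z$. The normalized Wick monomials in the variables $\hat u(k),\hat\theta(k)$ form an orthonormal basis for the complex $L^2$ space of the two white noises. We call them \textbf{states}, and call their factors sound and heat \textbf{quanta}. A quantum has \textbf{size} $p$, a power of two, if $p\le|k|<2p$. A \textbf{sound vector} is a function of $u$ alone.

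For a one-particle operator $t$, the operator $\Gamma(t)$ applies $t$ to every quantum, and $\dG(t)$ is the sum of its actions on single quanta. Let $N=\dG(1)$ be the degree and $S=\dG(k^2)$. Let $P$ be the sum of the wave numbers of the heat quanta, and $\Theta$ the projection on states with at least one heat quantum. For a positive diagonal operator $H$, write $\|F\|_H^2=\ip F{HF}$. Norms without a subscript are in $L^2$, and $\|\cdot\|_4$ is the $L^4$ norm. The Malliavin derivative in $u$ is $DF(x)$.

The generator of \eqref{eq:model} is
\[
L=-B-icP+A+V,
\]
where $B$ sums $e_u$ over the sound quanta and $e_\theta$ over the heat quanta. The operator $A$ comes from $u^2$, and $V$ from the terms containing $\gamma$. Both are antisymmetric. They are sums of operators $T-T^*$ with
\[
T=M^{-1/2}\sum_{k_1,k_2}t(k_1,k_2)\,a^*_{k_1}a^*_{k_2}a_{k_1+k_2},\qquad t\in i\R,\quad|t|\le C|k_1+k_2|.
\]
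Here $a_k$ annihilates a quantum of the appropriate kind. We call the three factors \textbf{legs}; the last is the parent and the others are its children. In $A$ all legs are sound. In $V$ exactly one leg is heat, and all legs have size at most $1$.

A \textbf{block} is the part of $T$ with given sizes $p_1,p_2,p_3$, where $p_3$ belongs to the parent. The two largest sizes are comparable. Let $N_i$ count the quanta with the kind and size of leg $i$. A given parent has at most $CM(p_1\wedge p_2)$ pairs of children, so Cauchy--Schwarz gives
\begin{equation}\label{eq:block}
|\ip G{TF}|\le Cp_3(p_1\wedge p_2)^{1/2}\,\|G\|_{N_1N_2}\|F\|_{N_3}.
\end{equation}
This uses only the bound on $|t|$.

The weight that matches KPZ scaling is
\[
E=\mu_0+S^{3/4}+S+\Theta .
\]
The number of quanta of size $p$ is at most $S/p^2$, and hence at most $N^{1/4}p^{-3/2}S^{3/4}$. Use these bounds for the parent and for the larger child, and sum over blocks. For $F,G$ of degree at most $i$ we get
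\begin{equation}\label{eq:Ebound}
|\ip G{AF}|+|\ip G{VF}|\lesssim i^{3/4}\|G\|_E\|F\|_E .
\end{equation}

\subsection{Resolvents}\label{sec:res}

Let $B'$ be a diagonal operator with entries in the sector $|\arg|\le\pi/4$, such that $1+\re B'$ is comparable to $1+S$ for fixed $M$. Let $L'$ be $-B'-icP+A+V$, or its compression to the span of any set of states.

\begin{lem}\label{lem:res}
If $\re z>0$ and $\|f\|_{(1+S)^{-1}}<\infty$, then $(z-L')F=f$ has a unique solution with $\|F\|_{1+S}<\infty$. It satisfies the energy identity
\begin{equation}\label{eq:energy}
\re z\,\|F\|^2+\|F\|_{\re B'}^2=\re\ip Ff .
\end{equation}
\end{lem}

\begin{proof}
Solve the equation compressed to degrees at most $i$ by Lax--Milgram, and take a weak limit. Given any solution, pair the equation with its part of degree at most $i$. By \eqref{eq:block} the boundary term is at most $C_M\sqrt i\,\|F_i\|_S\|F_{i+1}\|_S$, where $F_i$ is the part of degree $i$. This tends to zero along a subsequence. That proves \eqref{eq:energy}, and uniqueness follows.
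\end{proof}

Weak compactness and \eqref{eq:energy} also show that the resolvents converge strongly when a cutoff on the legs of $A$ is removed. This defines the stationary Markov process \eqref{eq:model}. Whenever $-B'$ is a Markov generator, the resolvent has norm at most $1/\re z$ on $L^4$. Note that $-\Theta$ generates the resampling of $\theta$.

Let $F^\natural$ be obtained by conjugating the coefficients of $F$ in the basis of states. This is complex conjugation followed by $x\mapsto-x$, so it preserves $L^4$. The matrix of $z-L'$ is complex symmetric, which means
\begin{equation}\label{eq:conj}
(z-L')^*F^\natural=\big((z-L')F\big)^\natural .
\end{equation}
Every estimate below therefore holds for adjoints as well.

\subsection{The Burgers equation and its polymer}

On sound vectors let $L_0=-S+A$, with resolvent $R_0(z)$ and semigroup $P_T$. By \cite{GP1,GP2} this is the generator of the Cole--Hopf solution of
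\[
\partial_tu=\partial_x^2u+\partial_xu^2+\sqrt2\,\partial_x\xi .
\]
So if $u_0=h'$, then $u_T(y)=\partial_y\log\int_\R e^{h(x)}Z(x,y)\,dx$. Here $Z$ is the time $T$ kernel of the stochastic heat equation with periodic noise. Let $\rho_y$ be the probability measure proportional to $e^{h(x)}Z(x,y)\,dx$. The kernel $Z$ is totally positive, so $\rho_y$ increases stochastically in $y$. The time-reversed process is minus a solution started from $-u_0$.

Let $K_1\ge K$ be a fixed power of $K$. Call $h$ \textbf{regular} if $|h(x)-h(y)|\le K_1(1+|x-y|)^{1/2}$ for all $x,y$. In equilibrium this fails with probability at most $e^{-K_1}$. The next lemma is a form of the local comparison of Cator and Pimentel \cite{CP}.

\begin{lem}[Polymer bounds]\label{lem:polymer}
There are absolute constants $C_1,C_2$ such that the following holds for $1\le T\le M^{9/10}$ and $x_0\in\R$. Put $\upsilon=K_1^{C_2}T^{-1/3}$, and call the set $|x-x_0|\le3K_1^{C_1}T^{2/3}$ the window. There are Brownian motions $g^\pm$ with drifts $\pm\upsilon$, independent of $h$, such that the increments of $g^-$ to the right of $x_0$ are independent of those of $g^+$ to the left of $x_0$. Outside an event of probability $e^{-K_1}$, independent of $h$:
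\begin{enumerate}
\item $\rho_y\big(|x-y|>K_1^{C_1}T^{2/3}\big)\le e^{-K_1}$ for all $y$ and all regular $h$.
\item The functions $g^\pm(x)\mp\upsilon x$ are regular in the window. For $x<x'$ and $y$ in the window,
\[
g^-(x')-g^-(x)-2\le\log\frac{Z(x',y)}{Z(x,y)}\le g^+(x')-g^+(x)+2 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
First take the noise on the line. The process $x\mapsto\log Z(x,y)+(x-y)^2/4T$ is stationary. Centre it by a constant $c_T=O(T)$ and divide by $T^{1/3}$. Then its value at a point, and its oscillation on an interval of length $T^{2/3}$, have tails at most $Ce^{-s^{3/2}/C}$ uniformly in $T\ge1$. See \cite[Theorem 1.3, Propositions 2.11 and 2.12]{CGH}. By a union bound, outside probability $e^{-2K_1}$,
\[
\Big|\log Z(x,y)+\frac{(x-y)^2}{4T}-c_T\Big|\le K_1^2\big(T^{2/3}+|x-y|\big)^{1/2}
\]
for all real $x$ and all integers $y$ within $M$ of $x_0$. The same holds with $x$ and $y$ exchanged. Beyond distance $K_1^{C_1}T^{2/3}/2$ the parabola beats both this error and a regular $h$. This gives (1) for these integers $y$, and monotonicity gives it for the points between them.

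Let $Y^\pm$ be independent Brownian motions with drifts $\pm\upsilon$, vanishing at $x_0$. Put
\[
g_0^-=Y^-,\qquad g_0^+(y)=Y^-(y)+\log\int_{-\infty}^ye^{Y^+-Y^-}.
\]
By \cite[Theorem 1.1]{GRSS} the increments of this pair are Brownian and jointly invariant. The formula displays the asserted independence. So we may take $g^\pm(x)=\log\int Z(x,y')e^{g_0^\pm(y')}dy'$.

For large $C_2$ and $x$ in the window, the shape bound shows that the probability measure proportional to $Z(x,y')e^{g_0^+(y')}dy'$ has mass at least $1/2$ to the right of the window. Now $e^{g^+(x')-g^+(x)}$ is the mean of $Z(x',y')/Z(x,y')$ under this measure, and the ratio increases in $y'$. This gives the upper bound in (2) with $\log2$ in place of $2$. The lower bound is symmetric.

On the ring, let the periodic noise agree with the noise on the line over an arc of length $M/2$. Take $x,y$ in the middle half of the arc. A Brownian bridge between them leaves the arc with probability at most $e^{-M^{11/10}/C}$. The Feynman--Kac moment formulas and Kolmogorov's criterion then show that the two kernels differ there by at most $e^{-M}$, outside probability $e^{-M}$. The contribution of $|x-y|\ge M/16$ is as small by a first moment bound. Since $T\le M^{9/10}$, these errors do not affect the estimates above. Finitely many arcs cover the ring.
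\end{proof}

We also use the two-point function of the stationary Burgers equation on the line. By Gaussian integration by parts it is the law of a variable $X_t$ sampled from the averaged measure $\rho_0$. This law is symmetric, and
\begin{equation}\label{eq:line}
\Ex|X_t|^{5/2}\le Ct^{5/3}\quad(t\ge C),\qquad t^{-2/3}X_t\Rightarrow2I(1).
\end{equation}
The bound is from \cite{BQS}. The limit follows from the convergence of the KPZ equation to the directed landscape \cite{Wu}, since the starting point of the stationary geodesic has the law of $I(1)$ by \cite{RV}.

Adding an independent zero mode to $u$ on the ring produces a full white noise, and translates the solution by a centred Gaussian of variance $4t^2/M$. The coupling in the last proof therefore gives, for $t\le M^{9/10}$,
\begin{equation}\label{eq:ringline}
\ip{\hat u(k)}{P_t\hat u(k)}\,e^{-2k^2t^2/M}=\Ex e^{-ikX_t}+\text{negligible}.
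\end{equation}

\section{Second class particles of the Burgers equation}\label{sec:burgers}

This section concerns $L_0$ only.

\subsection{Derivatives follow the second class particle}

Let $s$ be uniform on $[0,1]$ and independent of everything else. Let $Y$ be the inverse of the increasing map that sends $y$ to the $s$-quantile of $\rho_y$. The point $Y(x)$ separates the polymers that start to the left of $x$ from those that start to its right. It is the competition interface from $x$ at positive temperature. The following formula is of Helffer--Sj\"ostrand type \cite{HS}.

\begin{lem}\label{lem:HS}
If $U$ is a sound vector with $\|U\|_S<\infty$, then up to a term independent of $x$,
\[
DP_TU(x)=\Ex\big[DU(u_T)(Y(x))\mid u_0\big].
\]
\end{lem}

\begin{proof}
By approximation we may take $U$ to be a polynomial in finitely many modes. Perturbing $h$ in a periodic direction $\phi$ perturbs $u_T$ in the direction $\partial_y\rho_y(\phi)$. So the derivative of $U(u_T)$ is
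\begin{equation}\label{eq:chain}
-\int_\T\partial_yDU(u_T)(y)\,\rho_y(\phi)\,dy .
\end{equation}
Write $\rho_y(\phi)$ as the mean of $\phi(Y^{-1}(y))$ over $s$, substitute $y=Y(x)$, and integrate by parts. This turns \eqref{eq:chain} into the mean of $\int\phi'(x)DU(u_T)(Y(x))\,dx$.
\end{proof}

\subsection{Dissipation at the KPZ rate}

Call a vector \textbf{moderate} if it is the sum of one with $L^4$ norm at most $e^{\sqrt K}$ and one with negligible $L^2$ norm. Fix $\omega\in\R$ and put
\[
Q_T=\big(1+T(i\omega-L_0)\big)^{-1},\qquad\mathcal Y_T(F)=T^{-1}\re\ip F{(1-Q_T)F}.
\]
Let $\tau$ be an independent exponential time of mean $T$. Stationarity and \eqref{eq:energy} give
\begin{equation}\label{eq:Y}
\mathcal Y_T(F)=\frac1{2T}\Ex\big|F(u_0)-e^{\mp i\omega\tau}F(u_{\pm\tau})\big|^2=\|Q_T^*F\|_S^2+\frac1T\|F-Q_T^*F\|^2 .
\end{equation}

The idea of the next lemma is that a small bump in $h$ is forgotten, either forwards or backwards in time, unless a polymer starts from it.

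\begin{lem}\label{lem:hide}
Let $F$ be a moderate sound vector and $1\le m\le\mu_0^{-2/3}$. There is a $T$ with $1\le T\lesssim m^{3/2}$ such that
\[
\big\|\one\{\tfrac14\le m^2S\le1\}F\big\|^2\le CT\,\mathcal Y_T(F)+\text{\rm negligible}\cdot\|F\|_S .
\]
\end{lem}

\begin{proof}
Let $D_x$ be the derivative that perturbs $h$ by the tent $\phi_x(y)=m^{1/2}(1-|y-x|/m)_+$. Then $\mathsf N=m^{-1}\int D_x^*D_x\,dx$ equals $\dG(m^2k^2\hat\phi(mk)^2)$, where $\hat\phi$ is the transform of the unit tent. So $\mathsf N\le m^2S$, and $\mathsf N\ge m^2S/C$ on states with $m^2S\le1$. It is therefore enough to bound
\[
\mathsf q=\ip F{\mathsf N(1+m^2S)^{-1}F}=\int\Ex\big[\overline{F_x}\,D_xF\big]\frac{dx}m,\qquad F_x=D_x(1+m^2S)^{-1}F .
\]
We have
\begin{equation}\label{eq:Fx}
\int\|F_x\|^2\frac{dx}m+\iint\|D_yF_x\|^2\frac{dx\,dy}{m^2}\le\ip F{(\mathsf N+\mathsf N^2)(1+m^2S)^{-2}F}\le\mathsf q .
\end{equation}
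By Mehler's formula $D_xe^{-tm^2S}$ has norm at most $Ct^{-1/2}$ on $L^2$ and on $L^4$. Hence $F_x$ has negligible $L^2$ norm on any event of probability at most $Ce^{-K}$.

Use Lemma \ref{lem:polymer} with $K_1=K$ and $x_0=x$. Let $d=K^6m$, and choose $T\lesssim m^{3/2}$ so that $\upsilon\le d^{-1/2}$. Let $\mathcal O_x$ be the event that $\tau\in[T,2T]$ and that the kernel at time $\tau$ satisfies
\[
\log Z(x',y)-\log Z(x'',y)\ge\tfrac34\sqrt d
\]
for $|x'-x-d|\le1$, $|x''-x|\le m$ and all $y$ in the window. This event is independent of $u_0$. It has probability at least $1/C$, since $g^-(x+d)-g^-(x)\ge\sqrt d$ does.

Take a smooth $\varsigma\ge0$ vanishing on $(-\infty,-1/2]$ with $\varsigma(s)+\varsigma(-s)=1$. Put
\[
\chi_x^+=\varsigma\Big(\frac{h(x+d)-h(x)}{\sqrt d}\Big)\frac{\one_{\mathcal O_x}}{\Prob(\mathcal O_x)} .
\]
Define $\chi_x^-$ in the same way from $-h$ and the backward noise. Then $\Ex[\chi_x^++\chi_x^-\mid u_0]=1$.

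Suppose that $\chi_x^+\ne0$, that $h$ is regular, and that the conclusions of Lemma \ref{lem:polymer} hold. For $y$ in the window, $h+\log Z(\cdot,y)$ is larger near $x+d$ than on the support of $\phi_x$, by at least $\sqrt d/8$. Together with part (1) of that lemma this gives $\rho_y(\phi_x)\le2m^{1/2}e^{-K}$ for every $y$. The backward case is the same. So by \eqref{eq:chain}, the expectation of $\chi_x^\pm\overline{F_x}e^{\mp i\omega\tau}D_x[F(u_{\pm\tau})]$ is a negligible multiple of $\|F\|_S$.

Insert $\chi_x^++\chi_x^-$ in $\mathsf q$, subtract these terms, and integrate by parts in $u_0$. Up to the allowed error,
\[
\mathsf q=\sum_\pm\Ex\Big[\overline{\delta^\pm}\big(F(u_0)-e^{\mp i\omega\tau}F(u_{\pm\tau})\big)\Big],\qquad\delta^\pm=\int D_x^*(\chi_x^\pm F_x)\frac{dx}m .
\]
Both $\chi_x^\pm$ and $D_y\chi_x^\pm$ are bounded, and the latter vanishes unless $y$ is within $m$ of $x$ or $x+d$. The Skorokhod isometry and \eqref{eq:Fx} give $\Ex|\delta^\pm|^2\le C\mathsf q$. Now apply Cauchy--Schwarz and \eqref{eq:Y}.
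\end{proof}

\begin{prop}[Dissipation]\label{prop:diss}
Let $F$ be a moderate sound vector with $\|F\|_S<\infty$, and let $\mu=\re z\in[\mu_0,1]$. Then
\[
\|F\|_{\mu+E}\lesssim\|(z-L_0)F\|_{(\mu+E)^{-1}}+\text{\rm negligible}.
\]
\end{prop}

\begin{proof}
We omit negligible errors. Write $z=\mu+i\omega$, $f=(z-L_0)F$ and $\mathcal Y(F)=\sup_{T\ge1}\mathcal Y_T(F)$. Summing Lemma \ref{lem:hide} over dyadic $m$ gives
\begin{equation}\label{eq:sumhide}
\|F\|_{\mu+E}^2\lesssim\mu\|F\|^2+\|F\|_S^2+\mathcal Y(F).
\end{equation}
We claim that $F'=Q_T^*F$ satisfies $\mathcal Y(F')\le C\mathcal Y(F)$. For $T'\ge T/2$, note that $\mathcal Y_{T'}^{1/2}$ is a seminorm and that $\mathcal Y_{T'}(F-F')\le2\|F-F'\|^2/T'\le4\mathcal Y_T(F)$. For $T'<T/2$, use \eqref{eq:Y} and the resolvent identities
\[
Q_{T'}^*F'=\frac{TF'-T'Q_{T'}^*F}{T-T'},\qquad F'-Q_{T'}^*F'=\frac{T'}TQ_{T'}^*(F-F').
\]
The vector $F'$ is moderate, so \eqref{eq:sumhide} gives $\|F'\|_{\mu+E}^2\lesssim\mu\|F\|^2+\mathcal Y(F)$. Since $\mathcal Y_T(F)=\re\ip{F'}{f-\mu F}$, it follows that $\mathcal Y(F)\lesssim\|f\|^2_{(\mu+E)^{-1}}+\mu\|F\|^2$. Insert this in \eqref{eq:sumhide} and use \eqref{eq:energy}.
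\end{proof}

\subsection{Peaks and valleys}\label{sec:peaks}

Let $\mu\le1$, and let $\sigma\ge K$ be a fixed power of $K$ with $\sigma^{-400}\mu\ge\mu_0$. The constants in $\lesssim$ will not depend on this power. Introduce the scales
\[
\ell=\mu^{-2/3},\quad r=\sigma\ell,\quad r'=\sigma^{20}\ell,\quad r''=\sigma^{30}\ell,\quad\ell_T=T^{2/3}=\sigma^{130}\ell .
\]
Fix an even cutoff with values in $[0,1]$ that equals $1$ on $[-1,1]$, vanishes outside $[-2,2]$, and has Fourier transform $O(e^{-|x|^{1/2}})$. Let $\chi_1(k)$ be its value at $rk$, and let $1-\chi(k)$ be its value at $r'k$.

Split a sound vector into its slow and fast parts,
\[
U^s=\Gamma(\chi_1)U,\qquad U^f=U-U^s .
\]
Let $\zeta$ denote the sound modes with $|k|\le1/r'$. Given $\zeta$, the density of the small scale quanta of $F$ is
\[
\mathsf n_F(x)=\Ex\big[|\chi DF(x)|^2\mid\zeta\big].
\]
If $\|U\|_E\lesssim1$, then $\|U^f\|^2\lesssim\sigma^{3/2}/\mu$. The next lemma says that this mass sits in different places for forward and backward solutions.

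\begin{lem}[Separation]\label{lem:sep}
Let $U,U'$ be sound vectors of degree $\lesssim1$ with $\|U\|_E,\|U'\|_E\lesssim1$. Suppose that $\|U-P_TU\|^2$ and $\|U'-P_T^*U'\|^2$ are $\lesssim\sigma^{-5}/\mu$. Then there is a $\zeta$-measurable set $\mathcal S\subset\T$ such that
\[
\Ex\int_{\T\setminus\mathcal S}\mathsf n_{U^f}+\Ex\int_{\operatorname{dist}(x,\mathcal S)\le r''}\mathsf n_{U'^f}\lesssim\sigma^{-5}/\mu .
\]
\end{lem}

\begin{proof}
It suffices to prove this with $P_TU$ and $P_T^*U'$ in place of $U$ and $U'$. Indeed, project on the states that have no more quanta outside $\zeta$ than the degree of $U$. This fixes $U^f$ and decreases densities. After the projection, the density of $(U-P_TU)^f$ has total mean $\lesssim\sigma^{-5}/\mu$.

Cut $\T$ into cells of length between $r''$ and $2r''$, with centres $x_i$. Let $\Omega_i$ and $\Omega_i^*$ be the unions of the three and five cells centred at $x_i$. Let $o_i$ be the oscillation of $DP_TU$ on $\Omega_i^*$.

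On an interval $J$, the oscillation of a function is at most $C|J|^{1/4}$ times its $H^{3/4}(J)$ seminorm. So Lemma \ref{lem:HS} and Cauchy--Schwarz give $o_i^2\le Cq_im_i$, where
\[
q_i=\Ex\big[|Y(\Omega_i^*)|^{1/2}\mid u_0\big],\qquad m_i=\Ex\big[[DU(u_T)]^2_{H^{3/4}(Y(\Omega_i^*))}\mid u_0\big].
\]
As $Y$ is monotone, the intervals $Y(\Omega_i^*)$ have bounded overlap. Hence
\[
\sum_i\Ex m_i\le C\ip U{\dG(|k|^{3/2})U}\lesssim1 .
\]

Take $K_1$ larger than the square of the degrees of $U$ and $U'$. By hypercontractivity, events of probability $Ce^{-K_1}$ contribute negligibly to $\Ex m_i$. So we may assume that $h$ is regular and that $|h-h_\zeta|\lesssim\sqrt{r''}$, where $h_\zeta$ is the part of $h$ made of the modes $\zeta$.

The mean of $|Y(\Omega_i^*)|$ over $s$ is $\int\rho_y(\Omega_i^*)\,dy$. Apply Lemma \ref{lem:polymer} at $x_i$. This integral is $\lesssim\ell_T$, and it is negligible unless $\rho_y(\Omega_i^*)>e^{-K_1}$ for some $y$ in the window. For such a $y$, the function $h+\log Z(\cdot,y)$ oscillates by $\lesssim\sqrt{r''}$ on intervals of length $10r''$ in the window. So within distance $\ell_T$ of $x_i$ it exceeds its value at $x_i$ by $\lesssim\sqrt{r''}$.

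Bound its increments from below using $g^-$ to the right of $x_i$ and $g^+$ to the left. We obtain $q_i\lesssim\ell_T^{1/2}\pi(f_i)$ up to a negligible error. Here $f_i(x)=h_\zeta(x_i+x)-h_\zeta(x_i)$ and
\[
\pi(f)=\Prob\big(f(x)+\beta(x)-\upsilon|x|\le K^C\sqrt{r''}\ \text{ for all }|x|\le\ell_T\big),
\]
with $\beta$ a two-sided Brownian motion.

The multipliers $\chi$ and $\chi\chi_1$ kill constants, and their kernels have negligible mass beyond distance $r''$. Also $D\Gamma(\chi_1)=\Gamma(\chi_1)\chi_1D$, and $\Gamma(\chi_1)$ is a contraction for each fixed $\zeta$. Therefore, up to errors of negligible mean,
\[
\mathsf a_i:=\int_{\Omega_i}\mathsf n_{(P_TU)^f}\lesssim r''\ell_T^{1/2}\,\pi(f_i)\,\Ex[m_i\mid\zeta].
\]
Time reversal changes the sign of $h$. So the corresponding quantity $\mathsf a_i'$ for $P_T^*U'$ obeys the same bound with $\pi(-f_i)$.

The event defining $\pi$ is convex in $(f,\beta)$, so $\pi$ is log-concave by Pr\'ekopa's theorem \cite{Pr}. With the reflection principle this gives
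\[
\pi(f)\,\pi(-f)\le\pi(0)^2\lesssim(r''/\ell_T)^2 .
\]
Hence $\Ex\sum_i(\mathsf a_i\mathsf a_i')^{1/2}\lesssim(r'')^2\ell_T^{-1/2}=\sigma^{-5}/\mu$. Take $\mathcal S$ to be the union of the cells with $\mathsf a_i\ge\mathsf a_i'$.
\end{proof}

\section{Small scales are forgotten}\label{sec:small}

Let $S_u$ and $\DD$ sum $k^2$ and $|k|^{3/2+\eta}$ over the sound quanta, and let $B_\theta$ be the heat part of $B$. In this section only, $L$ denotes a member of the family
\begin{equation}\label{eq:family}
L=-S_u+A-t(bS_u+\nu\DD)-B_\theta-icP-\frac{\Theta}{Kt}+V,\qquad0<t\le1,\quad b\in\{0,1\}.
\end{equation}
Its symmetric part is $-B$ and its resolvent is $R(z)$. Here $\gamma$ and $\nu$ may vanish, and all estimates are uniform in $t$. The case $t=1$, $b=0$ is \eqref{eq:model} with $\theta$ resampled at rate $1/K$. On sound vectors, the case $t=b=1$, $\gamma=\nu=0$ is the Burgers equation with viscosity $2$.

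\begin{thm}[Comparison with the Burgers equation]\label{thm:small}
Fix $a>0$ and let $t=1$. For large $M$, if $\mu=\re z\in[\mu_0,M^{-1/10}]$ and $|z|\le K^a\mu$, then every sound vector $f$ of degree at most two satisfies
\[
\|R(z)f-R_0(z)f\|\le K^{-a}\|f\|/\mu .
\]
\end{thm}

\subsection{Solutions have low degree}

Let $N_0$ be a large power of $K$, chosen in the next proof. With $\mathsf p=\lceil(\log M)^3\rceil$ put
\[
\varpi=1+\big(2(1-e^{-N/N_0})\big)^{\mathsf p}.
\]
A vector is \textbf{$j$-tame} if $\|g\|_4+\|\varpi g\|\le M^j$. We only use $j\le\log M$. Since $\varpi\ge(3/2)^{\mathsf p}$ for $N\ge2N_0$, the part of a tame vector in those degrees is negligible. The next proof is a weighted energy estimate in the manner of Agmon \cite{Ag}.

\begin{lem}\label{lem:tame}
If $g$ is $j$-tame and $\re z\in[\mu_0,1]$, then $F=R(z)g$ is $(j+C)$-tame and $\|\varpi F\|_E\le M^{j+C}$.
\end{lem}

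\begin{proof}
The $L^4$ bound holds because $L$ is a Markov generator. Put $F_1=\varpi F$ and $F_2=e^{-N/4N_0}F_1$. The operators $e^{-sN}$ are Markov, so $\|F_2\|_4\le5^{\mathsf p}M^{j+1}$ and $F_2$ is moderate.

The increments of $\log\varpi$ are at most $C\mathsf pe^{-N/N_0}/N_0$. So \eqref{eq:energy} and \eqref{eq:Ebound} give
\begin{equation}\label{eq:agmon}
\|F_1\|_{\mu_0+B}^2\lesssim M^{2j+1}+N_0^{-1/4}\|F_2\|_E^2 .
\end{equation}
Clearly $\|\Theta F_2\|_E\lesssim\|F_2\|_B$. We apply Proposition \ref{prop:diss} to $(1-\Theta)F_2$. Apart from the weighted $g$, its image under $z-L_0$ has three terms, which we measure in $\|\cdot\|_{E^{-1}}$. Degrees above $KN_0$ contribute negligibly.

The first term is the commutator of the weight with $A+V$. By \eqref{eq:Ebound} it is $\lesssim N_0^{-1/4}\|F_2\|_E$.

The second comes from $t(bS_u+\nu\DD)$. H\"older's inequality gives $\DD\le N^{1/4-\eta/2}E$, so this term is $\lesssim N_0^{1/8-\eta/4}\|F_2\|_B$.

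The third is $(1-\Theta)VF_2$. For a sound vector $G$ we have $VG=-2\gamma\int\tilde u\tilde\theta\,\varphi\,\partial_xDG\,dx$. Bessel's inequality in the variable $\theta$ gives
\[
|\ip{VG}{F_2}|\le C\|G\|_S\,\big\|\sup|\tilde u|\cdot\Theta F_2\big\|.
\]
Now $\sup|\tilde u|\le K$ outside probability $e^{-K}$. By the $L^4$ bound, the third term is $\lesssim\|F_2\|_B$ up to a negligible error.

For large $N_0$ we conclude that $\|F_2\|_E\lesssim M^{j+1}+N_0^{1/8-\eta/4}\|F_1\|_B$. The last term of \eqref{eq:agmon} is then $\lesssim M^{2j+2}+N_0^{-\eta/2}\|F_1\|_B^2$. Choose $N_0$ so that the second summand is absorbed.
\end{proof}

From now on $N_0\lesssim1$. The vectors below are built from tame vectors by resolvents and by diagonal Markov operators such as $\Gamma(\chi_1)$ and $\mu_0E^{-1}$, so they are tame. \emph{In estimates we replace them by their parts of degree at most $2N_0$, and we omit negligible errors.} By Lemma \ref{lem:tame}, this changes each resolvent equation by a negligible amount in $\|\cdot\|_{E^{-1}}$.

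For such a vector $F$ and $\mu=\re z\in[\mu_0,1]$,
\begin{equation}\label{eq:max}
\|F\|_{\mu+E}\lesssim\|(z-L)F\|_{(\mu+E)^{-1}} .
\end{equation}
Indeed, the last proof bounds the left side by the right side plus $\|F\|_{\mu+B}$, and \eqref{eq:energy} controls the latter.

\subsection{Locality}

Use the scales of \S\ref{sec:peaks} and put $\mu'=\sigma^{-400}\mu$. The proof of the next lemma localizes quanta in space, a device familiar from \cite{DG}.

\begin{lem}\label{lem:local}
Let $U,U'$ be tame sound vectors with $\|U\|_E,\|U'\|_E\lesssim1$ and $\|L_0U\|^2,\|L_0^*U'\|^2\lesssim\mu'$. Then
\[
\mu^2|\ip{U'^f}{R(\mu)U^f}|\lesssim\sigma^{-1}.
\]
\end{lem}

\begin{proof}
We have $\|U-P_TU\|^2\le T^2\|L_0U\|^2\lesssim\sigma^{-10}/\mu$, and likewise for $U'$. So Lemma \ref{lem:sep} provides a set $\mathcal S$. Put $F=R(\mu)U^f$ and $G=R(\mu)^*U'^f$. By \eqref{eq:max},
\begin{equation}\label{eq:FG}
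\|F\|_{\mu+E},\ \|G\|_{\mu+E}\lesssim\sigma^{3/4}/\mu .
\end{equation}

Choose $i$ uniformly from $\{0,\dots,\lfloor\sigma^4\rfloor-1\}$. Let $\jmath(x)$ equal $1$ within distance $i\sigma^{26}\ell$ of $\mathcal S$, vanish beyond distance $(i+1)\sigma^{26}\ell$, and be linear in the distance in between. Its Lipschitz constant is at most $\mathsf l=\sigma^{-26}/\ell$. At every point the mean of $\jmath-\jmath^2$ over $i$ is at most $\sigma^{-4}$.

For fixed $\zeta$, let $\JJ=\Gamma(\mathsf t)$ act on all the other modes, sound and heat, where
\[
\mathsf t=1-\chi(1-\jmath)\chi=(1-\chi^2)+\chi\jmath\chi .
\]
Telescoping tensor products gives $(1-\JJ)^2\le\dG(1-\mathsf t)$ and $\JJ^2\le\Gamma(1-\chi^2)+\dG(\chi\jmath\chi)$. Also $\Gamma(1-\chi^2)U'^f=0$. So Lemma \ref{lem:sep} yields
\begin{equation}\label{eq:JU}
\|(1-\JJ)U^f\|^2+\|\JJ U'^f\|^2\lesssim\sigma^{-5}/\mu .
\end{equation}
We have
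\[
\ip{L^*G}{\JJ F}-\ip{\JJ G}{LF}=\ip G{\JJ U^f}-\ip{\JJ U'^f}F .
\]
By \eqref{eq:FG} and \eqref{eq:JU}, the right side differs from $\ip G{U^f}$ by $\lesssim\sigma^{-7/4}\mu^{-2}$. It remains to show that the left side has mean modulus $\lesssim\sigma^{-4}\|G\|_{\mu+E}\|F\|_{\mu+E}$. We give each contribution as a multiple of this product of norms.

\emph{Linear terms.} The operator $\Theta$ commutes with $\JJ$. The damping of the modes $\zeta$ contributes $\lesssim(\ell/r')^{3/2}$. On the other modes, the commutator is a sum of $\lesssim1$ terms that each contain a one-particle commutator $\chi[e,\jmath]\chi$.

For $e=ck$ this commutator has norm $C\mathsf l$, and it occurs only on states with heat, where $E\ge1$. For $e=|k|^\alpha$ with $3/2<\alpha\le2$, it is bounded by $C\ell\,\mathsf l$ as a form on the space with weight $\ell^{-\alpha}+|k|^\alpha$. For $\alpha=2$ this is the product rule. For $\alpha<2$, split the antisymmetric kernel $(\jmath(x)-\jmath(y))|x-y|^{-1-\alpha}$ at $|x-y|=\ell$. Use Schur's test on the far part and Cauchy--Schwarz against the $H^{\alpha/2}$ seminorm on the near part.

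\emph{Blocks with a very small leg.} Cut $A+V$ into blocks by a smooth dyadic partition of unity. Consider those whose smallest leg has size $q\le C/r'$, and let $p$ be the largest size. A state containing a quantum of size $p$ has $\mu+E\ge\mu+p^{3/2}$. So by \eqref{eq:block} such a block has form norm $\lesssim(q\ell)^{1/2}\lesssim\sigma^{-10}$.

We estimate the two terms of the commutator separately. Only the parts of $\JJ F$ and $\JJ G$ of degree $\lesssim1$ enter. Their norms are controlled by those of $F$ and $G$, because $\mathsf t$ is bounded for the weight $\mu+|k|^{3/2}+k^2$.

\emph{Other blocks.} These have the form $\int a_1(x)^*a_2(x)^*a_3(x)\,dx$. Here $a_j(x)$ annihilates the translate $\kappa_x$ of a rapidly decaying kernel of width $1/p_j$, and $\chi\kappa_x=\kappa_x$. Thus
\[
a_j(x)\JJ=\JJ\big(\jmath(x)a_j(x)+a_j'(x)\big),
\]
where $a_j'(x)$ annihilates $\chi((\jmath-\jmath(x))\kappa_x)$.

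By Schur's test, \eqref{eq:block} remains true with $a_j'$ in place of $a_j$, with an extra factor $C\mathsf l/p_j$ and with $N$ in place of $N_j$. The change from $N_j$ to $N$ costs at most $1+(p_j^{3/4}+p_j)\mu^{-1/2}$. So the terms with a primed leg contribute $\lesssim\mathsf l\,r'=\sigma^{-6}$.

The remaining terms are $\Ex\int(\jmath^2-\jmath)(x)\ip{a_1(x)a_2(x)G}{\JJ a_3(x)F}_\zeta\,dx$, and those with $F$ and $G$ exchanged. Bound the conditional inner product by the product of norms, which does not depend on $i$. Average over $i$ and use the proof of \eqref{eq:Ebound}. This contributes $\lesssim\sigma^{-4}$.
\end{proof}

\subsection{The error is squared}

Call a sound vector $U$ \textbf{admissible} at rate $\mu$ if $U$ and $L_0U$ are tame, $\|U\|_E\le1$ and $\|L_0U\|^2\le\mu$. Its correction is
\[
v=R(\mu)(L-L_0)U=R(\mu)(\mu-L_0)U-U .
\]
By \eqref{eq:max}, $\|v\|_{\mu+E}\lesssim1$. Taking suprema over admissible $U$, define
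\[
\delta_0(\mu)=\sup\mu^{1/2}\|v\|,\qquad\delta(\mu)=\sup\mu\|v\|_{E^{-1}+\mu^{-1}} .
\]
Both depend on the tameness index, and $\delta_0\le\delta$.

We need a simple estimate for slow vectors. Let $\sigma\ge1$, and let $\Psi$ be a sound vector of degree $\lesssim1$ whose quanta have $|k|\le2/r$, where $r=\sigma\ell$. Then
\begin{equation}\label{eq:slow}
\|L_0\Psi\|_{(\mu+E)^{-1}}+\|(L-L_0)\Psi\|_{E^{-1}}\lesssim\sigma^{-\eta}\|\Psi\|_E .
\end{equation}
Indeed, a block of $A$ that acts on $\Psi$ has a parent of size $q\le C/r$, and it contributes $\lesssim(q\ell)^{1/4}$ by \eqref{eq:block}. On such states $S+\DD\lesssim r^{-\eta}E$. Finally $V\Psi$ contains heat, and $\|V\Psi\|\lesssim\|\Psi\|_S\lesssim r^{-1/4}\|\Psi\|_E$.

\begin{lem}\label{lem:interp}
We have $\delta(\mu)\lesssim\delta_0(\mu)^\eta\lesssim1$.
\end{lem}

\begin{proof}
Since $E\ge\Theta$, we need only bound $\mu\ip\phi v$ for sound vectors $\phi$ of degree $\lesssim1$ with $\|\phi\|_E\le1$. Let $\Psi$ be the part of $\phi$ whose quanta all have $|k|\le1/r$. Then $\mu|\ip{\phi-\Psi}v|\le\sigma^{3/4}\delta_0$. As $\mu v=Lv+(L-L_0)U$, the adjoint form of \eqref{eq:slow} gives $\mu|\ip\Psi v|\lesssim\sigma^{-\eta}$. Take $\sigma=1\vee\delta_0^{-1}$.
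\end{proof}

\begin{prop}[First squaring inequality]\label{prop:square}
Let $\mu,\sigma$ be as in \S\ref{sec:peaks} and $\mu'=\sigma^{-400}\mu$. Then
\[
\delta(\mu')\lesssim\delta(\mu)^2+\sigma^{-\eta},
\]
provided the tameness index on the right exceeds that on the left by a constant $C$.
\end{prop}

\begin{proof}
Let $U$ be admissible at rate $\mu'$. Let $v$ and $v'$ be its corrections at rates $\mu$ and $\mu'$, so that $v'=v+(\mu-\mu')R(\mu')v$. Write $\delta=\delta(\mu)$.

The part $\Theta v'$ contributes $\lesssim\mu'^{1/2}$ to $\delta(\mu')$. By duality it remains to bound $\mu'\ip\phi{v'}$ for a sound vector $\phi$ with $\|\phi\|_{E\wedge\mu'}\le1$. The extremal $\phi$ is a multiple of $(E^{-1}+\mu'^{-1})(1-\Theta)v'$. So we may take $\phi$ tame, unless the norm in question is below $1/M$ and there is nothing to prove.

\emph{The backward solution.} Put $U'=\mu'R_0(\mu')^*\phi$ and $\phi_1=\mu'(\mu'+E)^{-1}\phi$. Then $\|\phi_1\|_E\le1$ and $\mu'\|\phi-\phi_1\|^2\le1$. Moreover
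\[
(\mu'-L_0^*)(U'-\phi_1)=\mu'(\phi-\phi_1)+L_0^*\phi_1 .
\]
By \eqref{eq:max} we get $\|U'\|_E\lesssim1$ and $\|L_0^*U'\|^2=\mu'^2\|U'-\phi\|^2\lesssim\mu'$. Thus $U'$ is admissible for the adjoint, up to a factor $\lesssim1$. Let $v^*$ be its adjoint correction at rate $\mu$. Then
\[
G:=\mu'R(\mu')^*\phi=U'+v^*+(\mu-\mu')R(\mu')^*v^* .
\]
The definition of $\delta$ and \eqref{eq:max} give $\|G-U'\|_{E\wedge\mu}\lesssim\delta$. Now
\[
\mu'\ip\phi{v'}=\mu'\ip\phi v+(\mu-\mu')\ip{G-U'}v+(\mu-\mu')\ip{U'}v .
\]
The first term is $\lesssim(\mu'/\mu)^{1/2}$ and the second is $\lesssim\delta^2$.

\emph{The first order term.} Write $R=R(\mu)$, $R_0=R_0(\mu)$ and
\[
X=\mu^2(R-R_0)=\mu^2R(L-L_0)R_0 .
\]
Then $\mu v=XU-\mu^{-1}XL_0U$. For a tame sound vector $\Psi$ we have $\mu R\Psi-\Psi=RL\Psi$, so $\|\mu R\Psi-\Psi\|_{\mu+E}\lesssim\|\Psi\|_E$. The same holds for $R_0$ and for the adjoints. Therefore $\|X^*U'\|\lesssim\mu^{1/2}$, and the term containing $L_0U$ is $\lesssim(\mu'/\mu)^{1/2}$.

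By \eqref{eq:slow} and \eqref{eq:max}, $\|\mu R_0U^s-U^s\|_E\lesssim\sigma^{-\eta}$. Using \eqref{eq:slow} again,
\[
|\ip{U'}{XU^s}|=|\ip{\mu R^*U'}{(L-L_0)\mu R_0U^s}|\lesssim\sigma^{-\eta}.
\]
The adjoint argument gives $|\ip{U'^s}{XU^f}|\lesssim\sigma^{-\eta}$. Finally $|\ip{U'^f}{XU^f}|\lesssim\sigma^{-1}$ by Lemma \ref{lem:local}, applied to $R$ and to $R_0$.
\end{proof}

We will twice use the following case of the two constants theorem. There is an absolute $\vartheta>0$ such that if a Banach space valued function $f$ is analytic on $\{|\arg t|<\pi/4,\ 1/8<|t|<8\}$, then
\begin{equation}\label{eq:twoconst}
\sup_{[1/2,4]}\|f\|\le\Big(\sup_{[1,2]}\|f\|\Big)^\vartheta\big(\sup\|f\|\big)^{1-\vartheta}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:small}]
Admissibility does not depend on $t$. For an admissible $U$, truncated in degree, the correction $v$ is analytic in the sector $|\arg t|<\pi/4$. Its source is $-t(bS_u+\nu\DD)U+VU$, where $VU$ contains heat and $\|VU\|\lesssim1$. So \eqref{eq:energy} gives
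\[
\mu\|v\|^2\lesssim|t| .
\]

Let $a'$ be a large constant and $\sigma=K^{3a'/\eta}$. By Lemma \ref{lem:interp}, $\delta\le K^{-a'}$ at every rate once $t$ is below a suitable power of $1/K$.

Suppose that $\delta(\mu)\le K^{-a'}$ for $t\in[t_1/2,t_1]$. By \eqref{eq:twoconst} and Lemma \ref{lem:interp}, $\delta(\mu)\lesssim K^{-a'\vartheta\eta}$ for $t\in[t_1,2t_1\wedge1]$. If $a'$ is large, a bounded number of applications of Proposition \ref{prop:square} restores the bound $K^{-a'}$ on this interval, at a smaller rate.

After $O(\log K)$ such steps we reach $t=1$. The rate has dropped by a factor $K^{O(\log K)}=M^{o(1)}$, and the tameness index has dropped by $O(\log K)=o(\log M)$. We may start from any rate at most $1$. Hence, at $t=1$ and for any fixed index, $\delta(\mu)\le K^{-a'}$ for all $\mu\in[\mu_0,M^{-1/10}]$.

Finally let $\|f\|^2=\mu$. Then $U=R_0(z)f$ is admissible at rate $\mu$ up to a factor $\lesssim K^a$, and $R(z)f-U=(1+(\mu-z)R(z))v$. Choose $a'$ large in terms of $a$.
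\end{proof}

\subsection{The memory of the sound current}

Let $J$ and $\tilde J$ be the $k$th Fourier coefficients of $u^2$ and $\tilde u^2$. Put $\mathfrak m=2m_2\Gamma(7/3)$.

\begin{prop}\label{prop:memory}
Let $t=1$, $|k|\asymp M^{-1/2}$ and $z=\lambda-ick$ with $\lambda\asymp M^{-5/6}$. Then
\[
\ip{\tilde J}{R(z)\tilde J}=(\mathfrak m+o(1))\,(-ick)^{-1/3}.
\]
\end{prop}

\begin{proof}
For the moment let $z$ be any point with $|z|\asymp M^{-1/2}$ and $\re z\ge\mu_0$. Write $\|\cdot\|_*$ for the norm with weight $(|z|+E)^{-1}$. Wave numbers beyond $M^5$ can be dropped from $J$ by \eqref{eq:energy}, and what remains is tame.

\emph{Step 1: reduction to the Burgers equation.} For a tame sound vector $f$ of degree two, $F=R(z)f$ satisfies
\begin{equation}\label{eq:freq}
\|F\|_{|z|+E}\lesssim\|f\|_* .
\end{equation}
To see this, note that $F_1=(z+E)^{-1}f$ obeys this bound and that $(z-L)(F-F_1)=(L+E)F_1$. So $\|F\|_E\lesssim\|f\|_*$ by \eqref{eq:max}. Pairing the equation with $F$ then gives $|z|\|F\|^2\lesssim|\ip Ff|+\|F\|_E^2$.

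A direct summation shows $\|J\|_*^2\le C|z|^{-1/3}$. The part of $J$ with wave numbers beyond $\sigma|z|^{2/3}$ contributes at most $C\sigma^{-1/2}|z|^{-1/3}$ to this, and the rest has squared $L^2$ norm at most $C\sigma|z|^{2/3}$.

So \eqref{eq:freq} allows us to replace $\tilde J$ by $J$. With the resolvent identity, it also allows us to increase $\re z$ to $K^{-a}|z|$ for a large constant $a$. Both errors are $o(|z|^{-1/3})$. Now take $\sigma$ to be a large power of $K$ and apply Theorem \ref{thm:small} to the low part of $J$. Whenever $\re z\ge K^{-a}|z|$, we get
\begin{equation}\label{eq:JJ}
|\ip J{(R(z)-R_0(z))J}|\le K^{-1}|z|^{-1/3}.
\end{equation}

\emph{Step 2: passage to the line.} For $e=\hat u(k)$ we have $L_0e=-k^2e+ikJ$, and so
\[
\ip e{R_0(z)e}=\frac1{z+k^2}-\frac{k^2\ip J{R_0(z)J}}{(z+k^2)^2}.
\]
By \eqref{eq:line} and \eqref{eq:ringline}, for times $s\le M^{9/10}$,
\[
\ip e{P_se}=1-\tfrac12k^2\Ex X_s^2+O\big(k^2+|k|^{5/2}s^{5/3}+k^2s^2/M\big).
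\]
Take Laplace transforms. For $\re z\ge K^{-a}|z|$ we obtain
\[
\ip J{R_0(z)J}=\mathsf C(z)+O(|z|^{-1/4}),\qquad\mathsf C(z)=\frac{z^2}2\int_0^\infty e^{-zs}\,\Ex X_s^2\,ds .
\]
By \eqref{eq:line}, $\Ex X_s^2\sim4m_2s^{4/3}$. So $z^{1/3}\mathsf C(z)\to\mathfrak m$ as $z\to0$ along any fixed ray in the right half plane.

\emph{Step 3: uniformity in the ray.} Apply Step 2 to the Burgers equation with viscosity $2$. By scaling, its variance at time $s$ is $16\,\Ex X_{s/8}^2$, so its function $\mathsf C$ is $2\mathsf C(8z)$. This equation belongs to the family \eqref{eq:family}, and \eqref{eq:JJ} gives
\[
\big|(8z)^{1/3}\mathsf C(8z)-z^{1/3}\mathsf C(z)\big|\le C/K .
\]
The function $\mathsf C$ does not depend on $M$. Use this inequality at $8^{-i}z$ on the ring of length $64^iM$, for every $i\ge1$. The errors have sum $o(1)$, and the points lie on one ray. Hence $z^{1/3}\mathsf C(z)=\mathfrak m+o(1)$, which completes the proof.
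\end{proof}

\section{Heat does not come back}\label{sec:heat}

We return to the operators $L$ and $B$ of \eqref{eq:model}, and study
\[
L_{\kappa,d}=L-\kappa\Theta-(d-1)B_\theta,\qquad0\le\kappa\le1,\quad|d|\ge1/8,\quad|\arg d|\le\pi/4 .
\]
Write $z=\lambda-ic\omega$ with $\lambda>0$, and call $\Delta=|P-\omega|$ the \textbf{detuning}. A heat leg of size $l$ changes $P$ by at least $l$. So \emph{one of the two states that it joins has $\Delta\ge l/2$.}

Let $\eps$ be a small absolute constant, fixed in Proposition \ref{prop:cascade}, and put $\eta_0=\eps/1000$. Define
\[
\mathsf W=\dG\big((|k|\wedge1)^\eps\big),\qquad W=(\log M)^{100},\qquad\NN(p)=W(p\wedge1)^{-\eps}.
\]
On states with $\mathsf W\le W$ there are at most $\NN(p)$ quanta of size at least $p$. \emph{In this section all operators are compressed to these states.} Lemma \ref{lem:trunc} shows that this is harmless.

\subsection{Counting quanta}

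For a block, let $p$ be its largest size and $l$ the size of its heat leg. Put $\mathsf r=p^{3/2}/l$, with $\mathsf r=\infty$ for blocks of $A$. There are at most $CW^{0.02}$ blocks with $p\le1$.

\begin{lem}\label{lem:blocks}
Let $T$ be a block with $p\le1$, or its adjoint. Then
\begin{align}
|\ip G{TF}|&\le C\NN(p)^{0.51}(1+\mathsf r^{-1/6})\|G\|_B\|F\|_B,\label{eq:BB}\\
|\ip G{TF}|&\le C\NN(p)^{1.01}p^{2/3}\|G\|\,\|F\|_B.\label{eq:LB}
\end{align}
If $\mathsf r\le1$, then $p^{2/3}$ in \eqref{eq:LB} may be replaced by $l^{1/6}p^{1/2}=l^{1/2}\mathsf r^{1/3}$. The sum of all blocks with $p>1$ obeys \eqref{eq:BB} with $p=1$ and $\mathsf r=\infty$.
\end{lem}

\begin{proof}
The number of quanta of a given kind and size $x$ is at most $\NN(x)$. It is also at most $B/e_u(x)$ for sound and $B/e_\theta(x)$ for heat. Note that $p^{-10\eta}\le\NN(p)^{0.01}$. Let $q$ be the smallest size in the block. The coefficient in \eqref{eq:block} is at most $Cpq^{1/2}$, and it is at most $Cqp^{1/2}$ if the parent is the smallest leg.

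For \eqref{eq:BB}, use $B$ on the parent and on the larger child. If the parent has size comparable to $p$, then $q^{1/2}\NN(q)^{1/2}\le p^{1/2}\NN(p)^{1/2}$ gives the constant $\NN(p)^{1/2}p^{-\eta}$. The same holds if the parent is a small sound leg. In both cases there is an extra factor $p^{-1/12}\asymp\mathsf r^{-1/6}$ when $B$ is used on a heat leg. If the parent is a small heat leg, the constant is $\NN(p)^{1/2}\mathsf r^{-1/6+\eta/2}p^{-5\eta/4}$. For $p>1$, the term $k^2$ in $e_u$ makes the bounds summable.

For \eqref{eq:LB}, use $B$ on the largest leg that acts on $F$, and $\NN$ on the other two. Apart from the stated power of $\NN(p)$, the constant is at most $p^{3/2-5/6}$. For the refinement we may assume that $q=l\ge p^{3/2}$. If $B$ is used on the heat leg, the constant is $l^{1/6}p^{1/2}$. Otherwise it is at most $l^{1/2}p^{1/4}(p/l)^{\eps/2}\le l^{1/6}p^{1/2}$.
\end{proof}

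For $k\le1$ put $\Delta_k=\Delta\one\{\Delta\ge k\}$, and let $F^{[k]}=\operatorname{sgn}(P-\omega)\one\{\Delta\ge k\}F$. Write $B'=B+\kappa\Theta+(d-1)B_\theta$.

\begin{lem}[Detuning]\label{lem:detune}
Let $(z-L_{\kappa,d})F=f$, where $L_{\kappa,d}$ may be further compressed to any set of states. Then
\[
\|F\|_{\Delta_k}^2\le C\NN(k)^{0.9}\|F\|_{|B'|}^2+C|\ip{F^{[k]}}f| .
\]
This remains true if the matrix entries of $A+V$ are multiplied by bounded functions of the legs.
\end{lem}

\begin{proof}
Write $x=\|F\|_{\Delta_k}$, $y=\|F\|_{|B'|}$ and $\NN=\NN(k)$. Pair the equation with $F^{[k]}$ and take imaginary parts. This bounds $|c|x^2$ by $|\ip{F^{[k]}}f|+y^2$ plus the contributions of the blocks. Note that $\|F^{[k]}\|\le k^{-1/2}x$.

A block with $p\le k\NN^{-2}$ contributes at most $Cxy$ by \eqref{eq:LB}. For the others, $\NN(p)\le\NN^{1+2\eps}$. If $\mathsf r\ge\NN^{-2}$, then \eqref{eq:BB} gives $C\NN^{0.86}y^2$.

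If $\mathsf r<\NN^{-2}$, use the refined form of \eqref{eq:LB}. Put the $L^2$ norm on $F^{[k]}$ when $l\le2k$, and otherwise on the side where $\Delta\ge l/2$. This gives $C\NN^{0.36}xy$. Sum over the blocks and absorb $x$.
\end{proof}

\begin{lem}[Truncation]\label{lem:trunc}
Let $d=1$ and $\lambda\ge1/M$, and let $e$ be a state of degree one. The compression to $\mathsf W\le W$ changes $\ip e{(z-L_{\kappa,1})^{-1}e}$ by a negligible amount.
\end{lem}

\begin{proof}
Let $F$ solve the compressed equation with source $e$. Put $s=W^{-0.95}$ and $F_1=e^{s\mathsf W}F$. Then $F_1$ solves an equation in which each block is multiplied by $1+O(s(p\wedge1)^\eps)$. Let $y=\|F_1\|_{\lambda+B'}+M$. Lemma \ref{lem:detune} gives $\|F_1\|_{\Delta_k}\le C\NN(k)^{0.45}y$.

We claim that $|\ip{F_1}{TF_1}|\le C\NN(p)^{0.91}y^2$ for each block, with any bounded multiplier in its kernel. If $\mathsf r\ge\NN(p)^{-2.4}$, this is \eqref{eq:BB}. Otherwise $l\ge p^{3/2}$, so $\NN(l)\le\NN(p)^{3/2}$. The refined form of \eqref{eq:LB}, with the $L^2$ norm on the side where $\Delta\ge l/2$, then gives the exponent $1.01-0.8+0.675<0.91$.

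The unweighted blocks are antisymmetric, and $(p\wedge1)^\eps\NN(p)^{0.91}\le W^{0.91}$. So all blocks together contribute at most $CsW^{0.93}y^2=o(y^2)$ to the energy identity for $F_1$. Hence $y\le CM$.

The error that $F$ leaves in the uncompressed equation comes from states with $\mathsf W\ge W-3$. Its norm with weight $(1+S)^{-1}$ is therefore at most $M^Ce^{-W^{0.05}}$. Conclude by \eqref{eq:energy}.
\end{proof}

Define
\[
\tn F_k^2=\|F\|^2_{B+\kappa\Theta+\Delta_k}.
\]
In the setting of Lemma \ref{lem:detune}, with unmodified blocks, \eqref{eq:energy} gives
\begin{equation}\label{eq:apriori}
\tn F_k^2\le C\NN(k)\big(|\ip Ff|+|\ip{F^{[k]}}f|\big).
\end{equation}
In particular, each compressed resolvent maps the dual norm to $\tn\cdot_k$ with norm at most $C\NN(k)$.

\subsection{Resonances}

Let $V_l$ be the part of $V$ whose heat leg has size $l$. Let $V_l'$ be the part of $V_l$ in which two sound quanta merge into a heat quantum. Let $O_l$ project on the states that contain a heat quantum of size $l$ and have $\Delta\le l^{3/2}$. We call $O_lV_l'$ and its adjoint the \textbf{resonant} part of $V_l$.

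\begin{lem}\label{lem:reson}
Let $k\le l^{3/2}/2$ and write $V_l=O_lV_l'-(O_lV_l')^*+V_l''$. Then, with an absolute exponent $C$,
\begin{align*}
|\ip G{V_l''F}|&\le\NN(l)^C\,l^{1/12}\,\tn G_k\tn F_k,\\
|\ip G{O_lV_l'F}|&\le\NN(l)^C\,l^{5/6}\,\|O_lG\|\,\tn F_k .
\end{align*}
In particular $V_l$ has form norm at most $\NN(l)^C$.
\end{lem}

\begin{proof}
We suppress powers of $\NN(l)$ and take both triple norms equal to $1$. The part of a vector that contains a sound quantum of size $p\ge l$ has norm at most $p^{-3/4}$. The part with $\Delta\ge l/2$ has norm at most $l^{-1/2}$.

Suppose the heat leg is a child. If $l\asymp p$, then \eqref{eq:LB} gives $l^{2/3}l^{-1/2}$. Otherwise both states contain sound of size about $p$, and \eqref{eq:block} gives
\[
pl^{1/2}\,p^{-3/4}\min(p^{-3/4},l^{-1/2})\le l^{1/6}.
\]
Suppose the heat leg is the parent, so that the coefficient is at most $lp^{1/2}$. If the state containing the parent has $\Delta\ge l/2$, we get $lp^{1/2}l^{-1/2}p^{-3/4}\le l^{1/4}$. If not, the other state has $\Delta\ge l/2$, and its norm is at most $\min(p^{-3/4},l^{-1/2})\le p^{-1/2}l^{-1/6}$. We are left with $l^{5/6}$ times the norm of the side containing the parent. Where $\Delta>l^{3/2}$, that norm is at most $l^{-3/4}$.
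\end{proof}

\subsection{There is no cascade to long heat waves}

Let $H$ be a large absolute constant, and assume that $\eps H\le1/2000$. Let $k_0$ be the largest power of two below $W^{-4000H}$. Put $k_{j+1}=k_j/\varrho_j$, where $\varrho_j$ is the least power of two above $\NN(k_j)^H$. Then $\varrho_j\le k_j^{-1/1000}$ and $\varrho_{j+2}\le\varrho_j^{1.01}$.

Let $\Lambda$ be the largest modulus of a heat wave number in a state, and $\Lambda=0$ if there is no heat. Put
\[
\mathsf Q_j=\one\{\Lambda<k_{j+2}\},\qquad\mathsf Z_j=\one\{k_{j+1}\le\Lambda<k_j\},\qquad\tn\cdot_{(j)}=\tn\cdot_{k_j^{10}} .
\]
We write $\preccurlyeq$ for inequalities up to a factor $\NN(k_j)^C$, where $C$ is absolute and does not depend on $H$ or $\eps$. Let $\alpha_j(d)$ be the least constant such that
\[
\tn{\mathsf Z_jF}_{(j)}\le\alpha_j(d)\tn{\mathsf Q_jF}_{(j)}\qquad\text{whenever }(1-\mathsf Q_j)(z-L_{\kappa,d})F=0 .
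\]
For such $F$, the vector $(1-\mathsf Q_j)F$ solves a compressed equation with source $(1-\mathsf Q_j)V\mathsf Q_jF$. Only heat legs with $l\ge k_{j+2}$ occur in this source. By Lemma \ref{lem:reson} and \eqref{eq:apriori}, the map $\mathsf Q_jF\mapsto F$ has norm $\preccurlyeq1$. It is analytic in $d$. So $\alpha_j(d)$ is the norm of an analytic function, and $\alpha_j(d)\preccurlyeq1$.

\begin{lem}[Second squaring inequality]\label{lem:square2}
If $d\ge1$ and $|\omega|<k_{j+4}$, then $\alpha_{j+2}(d)\preccurlyeq\alpha_j(d)^2+\varrho_j^{-5/6}$.
\end{lem}

\begin{proof}
Let $f=(z-L_{\kappa,d})F$ be supported on $\Lambda<k_{j+4}$, with $\tn{\mathsf Q_{j+2}F}_{(j+2)}=1$. Let $g$ be supported on $k_{j+3}\le\Lambda<k_{j+2}$, with norm $1$ in the dual of $\tn\cdot_{(j+2)}$. We must bound $\ip gF$.

Solve $(z-L_{\kappa,d})^*G=g$. Then $\tn F_{(j)},\tn G_{(j)}\preccurlyeq1$. Both sources are supported on $\Lambda<k_{j+2}$, so by \eqref{eq:conj},
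\begin{equation}\label{eq:both}
\tn{\mathsf Z_jF}_{(j)},\ \tn{\mathsf Z_jG}_{(j)}\preccurlyeq\alpha_j(d).
\end{equation}

Let $l_1,l_2,\dots$ be the heat wave numbers of a state that are below $k_{j+1}$ in modulus, and put
\[
\Xi=\sum_i|l_i|+\Big|\sum_il_i-\omega\Big| .
\]
Let $s_0=k_{j+3}/4$. Choose $s$ uniformly in $[s_0,2s_0]$, and let $\Pi=\one\{\Xi\le s\}$. On the support of $f$ we have $\Xi\le3\NN(k_{j+4})k_{j+4}\le s_0$, and on the support of $g$ we have $\Xi\ge k_{j+3}$. So $\Pi f=f$ and $\Pi g=0$. It follows that
\[
\ip gF=\ip G{[L_{\kappa,d},\Pi]F}=\sum_{l<k_{j+1}}\ip G{[V_l,\Pi]F}.
\]
Suppose an operator changes $\Xi$ by at most $x$. Then its commutator with $\Pi$ involves only states with $|\Xi-s|\le x$. By Cauchy--Schwarz, averaging over $s$ gains a factor $Cx/s_0$.

For $l<s_0^3$, the operator $V_l$ changes $\Xi$ by at most $4l$. It has norm at most $\NN(l)^Cl^{-1/12}$ by \eqref{eq:BB}. So these terms contribute at most $s_0$ in total.

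For $l\ge s_0^3$, use Lemma \ref{lem:reson}. The terms $V_l''$ contribute $\preccurlyeq k_j^{1/12}$. Split the resonant part according to the value of $\Lambda$ in the state that contains the parent.

If $\Lambda\ge k_j$, that part of the vector has norm $\preccurlyeq k_j^{-5/6}$. The contribution is $\preccurlyeq\varrho_j^{-5/6}$.

If $k_{j+1}\le\Lambda<k_j$, then both states lie in the range of $\mathsf Z_j$. By \eqref{eq:both} the contribution is $\preccurlyeq\alpha_j(d)^2$.

If $\Lambda<k_{j+1}$, then the last term of $\Xi$ equals $\Delta$ in both states. Creating the parent adds its modulus to $\sum|l_i|$, and resonance forces $\Delta$ to drop by the same amount up to $2l^{3/2}$. So $\Xi$ changes by at most $2l^{3/2}$. It can cross $s$ only if $l\le Cs_0$. The contribution is $\preccurlyeq s_0^{1/2}$.
\end{proof}

\begin{prop}[No cascade]\label{prop:cascade}
For every large $H$ one can choose $\eps>0$ so that the following holds. There is an index $j_1$ with $k_{j_1}\ge K^{-1/2}$ such that $\alpha_j(1)\le\varrho_j^{-1/2}$ whenever $j\ge j_1$ and $|\omega|<k_{j+2}$.
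\end{prop}

\begin{proof}
First take $j\in\{0,1\}$ and $d$ large. Let $F'=(1-\mathsf Q_j)F$ with $\tn{\mathsf Q_jF}_{(j)}=1$. By \eqref{eq:LB} its source has $L^2$ norm $\preccurlyeq1$. So \eqref{eq:energy} gives $\|F'\|\preccurlyeq d^{-1}k_{j+2}^{-2}$, and \eqref{eq:apriori} gives $\tn{F'}_{(j)}^2\preccurlyeq\|F'\|$. Hence $\alpha_j(d)\le\varrho_j^{-1/2}$ for $d\ge k_0^{-C}$.

Suppose that $\alpha_j\le\varrho_j^{-1/2}$ on $[d,2d]$, with $d\ge2$. If $H$ is large, \eqref{eq:twoconst} gives $\alpha_j\le\varrho_j^{-\vartheta/4}$ on $[d/2,d]$. For $x\ge\vartheta/4$, Lemma \ref{lem:square2} shows that
\[
\alpha_j\le\varrho_j^{-x}\quad\text{implies}\quad\alpha_{j+2}\le\varrho_{j+2}^{-\min(3x/2,\,1/2)} .
\]
So the exponent $1/2$ is restored on $[d/2,d]$ after a bounded number of levels, and it then persists.

We reach $d=1$ by a level $j_1\le C_H\log\log M$, where $C_H$ does not depend on $\eps$. Finally,
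\[
\log(1/k_{j+1})\le(1+\eps H)\log(1/k_j)+2H\log W .
\]
So $\log(1/k_{j_1})\le(\log M)^{1/5}$ once $\eps$ is small in terms of $H$.
\end{proof}

\subsection{Turning off the resampling}

Fix $s>0$, let $k=k_n$ and take $d=1$. We treat two cases together.

\begin{description}
\item[Sound.] Let $\lambda=sn^{-3/2}$, $\omega=0$ and $f=\hat u(k)$. Let $F=(z-L_{\kappa,1})^{-1}f$.
\item[Heat.] Let $\lambda=sn^{-5/3}$, $\omega=k$, $e=\hat\theta(k)$ and $f=Ve=i\gamma k\varphi(k)\tilde J$. Let $F$ solve the equation with source $f$, compressed to the orthogonal complement of $e$.
\end{description}

In both cases put $\Sigma(\kappa)=\ip fF$.

\begin{prop}\label{prop:off}
We have $\Sigma(0)=(1+o(1))\Sigma(1/K)+o(n^{-5/3})$.
\end{prop}

\begin{proof}
By \eqref{eq:conj}, $|\Sigma'(\kappa)|\le\|\Theta F\|^2$. This is at most $|\Sigma|/\lambda$ by \eqref{eq:energy}. We show that for $\kappa\le1/K$,
\begin{equation}\label{eq:emit}
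\kappa\|\Theta F\|^2\le W^{-1}\big(|\Sigma|+n^{-5/3}\big).
\end{equation}
Gronwall's inequality then finishes the proof, because $\int_0^1\min(\lambda^{-1},(W\kappa)^{-1})\,d\kappa=o(1)$.

The source contains no heat, so $\ip{F^{[x]}}f$ is $0$ or $\pm\overline\Sigma$. By \eqref{eq:apriori}, $\tn F_x^2\le C\NN(x)|\Sigma|$ for every $x\le1$. Also $\|F\|_B^2\le|\Sigma|$.

States with $\Lambda\ge\kappa^{1/2}$ have $\kappa\le C\kappa^{1/7}B$. They contribute at most $CK^{-1/7}|\Sigma|$ to \eqref{eq:emit}.

For $j\ge j_1$ with $k_{j+2}>|\omega|$, the vector $(z-L_{\kappa,1})F$ is supported on $\Lambda<k_{j+2}$. So Proposition \ref{prop:cascade} gives
\[
\kappa\|\mathsf Z_jF\|^2\le\tn{\mathsf Z_jF}_{(j)}^2\preccurlyeq\varrho_j^{-1}|\Sigma| .
\]
For large $H$ this is at most $W^{-2}|\Sigma|$, and only $O(\log M)$ of these terms are nonzero. This proves \eqref{eq:emit} for sound.

For heat, take $k>0$ without loss of generality, and choose $j$ with $k^{0.51}\le k_{j+1}\le k^{1/2}$. It remains to treat the states that contain heat below $k_{j+1}$. Let $\Pi$ project on the states with no heat below $k_{j+1}$ and no sound below $p_0=k^{5/6}$. Put $Y=\Pi F$, and use the norm $\tn\cdot=\tn\cdot_{M^{-2}}$. It is equivalent to $\tn\cdot_{(j)}$ on the range of $\mathsf Z_j$, and $\NN(M^{-2})\preccurlyeq1$. We claim that
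\begin{equation}\label{eq:last}
\tn{F-Y}\preccurlyeq\varrho_j^{-1/2}\big(|\Sigma|+k^{5/3}\big)^{1/2}.
\end{equation}
For large $H$ this completes the proof of \eqref{eq:emit}.

By \eqref{eq:apriori} it suffices to bound $\ip X{f+(A+V)Y}$ for $\tn X=1$. Here $X$ is orthogonal to $e$ and to the range of $\Pi$, and by translation invariance its states have total wave number $k$. We have $\tn Y\preccurlyeq|\Sigma|^{1/2}$. Every state in the range of $\Pi$ has $B+\Delta\ge k$, since it either has no heat or has heat above $k^{0.51}$. Hence $\|Y\|\le k^{-1/2}\tn Y$.

The vector $(1-\Pi)f$ has norm at most $Ckp_0^{1/2}$ and detuning $k$. It contributes at most $Ck^{5/6+1/12}$. The other contributions are listed as multiples of $|\Sigma|^{1/2}$, in the sense of $\preccurlyeq$.

Consider first a block with no heat leg below $k_{j+1}$. To leave the range of $\Pi$, it must create sound below $p_0$. If $p\le Cp_0$, then \eqref{eq:LB} gives $p_0^{2/3}k^{-1/2}=k^{1/18}$. Otherwise the created quantum is the smallest leg, of size $q\le p_0$, and \eqref{eq:block} gives the following.
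\begin{itemize}
\item For $A$, when $q$ is a child: $pq^{1/2}p^{-3/4}\min(p^{-3/4},k^{-1/2})\le q^{1/2}k^{-1/3}\le k^{1/12}$.
\item For $A$, when $q$ is the parent: $qp^{1/2}q^{-3/4}\min(p^{-3/4},k^{-1/2})\le q^{1/4}k^{-1/6}\le k^{1/24}$.
\item For $V$, using $B$ on both sides: $(q/p)^{1/4}p^{-1/12}\le k^{1/30}$, since $p\ge k^{0.51}$.
\end{itemize}

Next consider $V_l$ with $l<k_{j+1}$. The term $V_l''$ gives $k^{1/24}$. In the resonant part, the heat parent lies in $X$. As in Lemma \ref{lem:square2}, the states of $X$ with $\Lambda\ge k_j$ give $\varrho_j^{-5/6}$. Those in the range of $\mathsf Z_j$ give $\varrho_j^{-1/2}$, by Proposition \ref{prop:cascade} applied to $F$.

Each remaining state has exactly one heat quantum, and resonance forces $l\asymp k$. It differs from $e$ and has total wave number $k$, so it contains sound. That sound is inherited from $Y$, so it lies above $p_0$. This part of $X$ has norm $\preccurlyeq p_0^{-3/4}$, and it gives $k^{5/6}k^{-5/8}=k^{5/24}$.

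Since $k^{1/30}\le\varrho_j^{-1/2}$, we have proved \eqref{eq:last}.
\end{proof}

\section{The two peaks}

\subsection{Proof of the main theorem}

Fix $s>0$ and write $k=k_n$.

For sound, let $e=\hat u(k)$ and $z=sn^{-3/2}$. Lemma \ref{lem:trunc}, Proposition \ref{prop:off} and Theorem \ref{thm:small} give
\[
n^{-3/2}\ip e{(z-L)^{-1}e}=n^{-3/2}\ip e{R_0(z)e}+o(1).
\]
By \eqref{eq:line} and \eqref{eq:ringline}, the right side converges to the Laplace transform at $s$ of $t\mapsto\Ex e^{-2iqt^{2/3}I(1)}$. By scale invariance, $2t^{2/3}I(1)$ has the law of $I(2\sqrt2\,t)$.

For heat, let $e=\hat\theta(k)$, $\lambda=sn^{-5/3}$ and $z=\lambda-ick$. Put $\kappa'=\lambda+\kappa+e_\theta(k)$. The Schur complement formula gives
\[
\ip e{(z-L_{\kappa,1})^{-1}e}=\frac1{\kappa'+\Sigma(\kappa)},\qquad\ip{Ve}{(z-L_{\kappa,1})^{-1}Ve}=\frac{\kappa'\,\Sigma(\kappa)}{\kappa'+\Sigma(\kappa)} .
\]
These identities hold with or without the compression to $\mathsf W\le W$.

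Take $\kappa=1/K$ and no compression. By Proposition \ref{prop:memory}, the second expression is
\[
(\mathfrak m+o(1))\,\gamma^2k^2(-ick)^{-1/3}.
\]
This is much smaller than $\kappa'$, so $\Sigma(1/K)$ has the same asymptotics. By Lemma \ref{lem:trunc} and the first identity, this remains true with the compression. Proposition \ref{prop:off} carries it to $\kappa=0$, and Lemma \ref{lem:trunc} removes the compression again. Since $n^{5/3}e_\theta(k)\to0$, we obtain
\[
n^{-5/3}\ip e{(z-L)^{-1}e}\to\frac1{s+\mathfrak m\gamma^2q^2(-icq)^{-1/3}} .
\]
This is the Laplace transform of the right side of \eqref{eq:heat}.

Finally, the left sides of \eqref{eq:sound} and \eqref{eq:heat} are covariances of stationary processes with unit variance. As functions of $t$ they are characteristic functions of probability measures, and their Laplace transforms are the Stieltjes transforms of those measures. We have shown that these transforms converge for every $s>0$. The limits are asymptotic to $1/s$ as $s\to\infty$, so no mass escapes and the measures converge weakly. L\'evy's theorem then gives locally uniform convergence in $t$. This proves Theorem \ref{thm:main}.\qed

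\subsection{Questions}

\paragraph{Short range noise.} Prove Theorem \ref{thm:main} for $\nu=0$. Sections \ref{sec:burgers} and \ref{sec:small} already cover this case. What is missing is a substitute for the damping used in Lemmas \ref{lem:trunc} and \ref{lem:reson}.

\paragraph{Beyond two points.} Show that the pair $(u,\theta)$ converges, each on its own time scale, to the stationary KPZ fixed point and an independent Ornstein--Uhlenbeck process with a stable generator.

\begin{thebibliography}{99}\small

\bibitem{Ag} S. Agmon. \emph{Lectures on exponential decay of solutions of second-order elliptic equations}. Princeton University Press, 1982.

\bibitem{ABGS} R. Ahmed, C. Bernardin, P. Gon\c calves and M. Simon. A microscopic derivation of coupled SPDE's with a KPZ flavor. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 58 (2022).

\bibitem{BQS} M. Bal\'azs, J. Quastel and T. Sepp\"al\"ainen. Fluctuation exponent of the KPZ/stochastic Burgers equation. \emph{J. Amer. Math. Soc.} 24 (2011). arXiv:0909.4816.

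\bibitem{vB} H. van Beijeren. Exact results for anomalous transport in one-dimensional Hamiltonian systems. \emph{Phys. Rev. Lett.} 108 (2012). arXiv:1106.3298.

\bibitem{BFS} C. Bernardin, T. Funaki and S. Sethuraman. Derivation of coupled KPZ-Burgers equation from multi-species zero-range processes. \emph{Ann. Appl. Probab.} 31 (2021).

\bibitem{BGJ} C. Bernardin, P. Gon\c calves and M. Jara. 3/4-fractional superdiffusion in a system of harmonic oscillators perturbed by a conservative noise. \emph{Arch. Ration. Mech. Anal.} 220 (2016).

\bibitem{CCGO} G. Cannizzaro, P. Cardoso, L. Gr\"afner and A. Occelli. Equilibrium fluctuations for a multi-species particle system with long jumps. arXiv:2604.03777.

\bibitem{CP} E. Cator and L. Pimentel. On the local fluctuations of last-passage percolation models. \emph{Stochastic Process. Appl.} 125 (2015).

\bibitem{CGH} I. Corwin, P. Ghosal and A. Hammond. KPZ equation correlations in time. \emph{Ann. Probab.} 49 (2021). arXiv:1907.09317.

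\bibitem{DS} H. Da Cunha and M. Sasada. Stationary fluctuations for an exclusion process with mass and energy conservation. arXiv:2606.01937.

\bibitem{DOV} D. Dauvergne, J. Ortmann and B. Vir\'ag. The directed landscape. \emph{Acta Math.} 229 (2022).

\bibitem{DG} J. Derezi\'nski and C. G\'erard. Asymptotic completeness in quantum field theory. Massive Pauli--Fierz Hamiltonians. \emph{Rev. Math. Phys.} 11 (1999).

\bibitem{FSS} P. L. Ferrari, T. Sasamoto and H. Spohn. Coupled Kardar--Parisi--Zhang equations in one dimension. \emph{J. Stat. Phys.} 153 (2013). arXiv:1306.5643.

\bibitem{GRSS} S. Groathouse, F. Rassoul-Agha, T. Sepp\"al\"ainen and E. Sorensen. Jointly invariant measures for the Kardar--Parisi--Zhang equation. arXiv:2309.17276.

\bibitem{GP1} M. Gubinelli and N. Perkowski. Energy solutions of KPZ are unique. \emph{J. Amer. Math. Soc.} 31 (2018).

\bibitem{GP2} M. Gubinelli and N. Perkowski. The infinitesimal generator of the stochastic Burgers equation. \emph{Probab. Theory Related Fields} 178 (2020). arXiv:1810.12014.

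\bibitem{HS} B. Helffer and J. Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74 (1994).

\bibitem{JKO} M. Jara, T. Komorowski and S. Olla. Superdiffusion of energy in a chain of harmonic oscillators with noise. \emph{Comm. Math. Phys.} 339 (2015).

\bibitem{LQSY} C. Landim, J. Quastel, M. Salmhofer and H.-T. Yau. Superdiffusivity of asymmetric exclusion process in dimensions one and two. \emph{Comm. Math. Phys.} 244 (2004).

\bibitem{PSS} V. Popkov, J. Schmidt and G. M. Sch\"utz. Universality classes in two-component driven diffusive systems. \emph{J. Stat. Phys.} 160 (2015).

\bibitem{PS} M. Pr\"ahofer and H. Spohn. Exact scaling functions for one-dimensional stationary KPZ growth. \emph{J. Stat. Phys.} 115 (2004).

\bibitem{Pr} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34 (1973).

\bibitem{QS} J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36 (2023).

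\bibitem{QV} J. Quastel and B. Valk\'o. $t^{1/3}$ superdiffusivity of finite-range asymmetric exclusion processes on $\Z$. \emph{Comm. Math. Phys.} 273 (2007).

\bibitem{RV} M. Rahman and B. Vir\'ag. Infinite geodesics, competition interfaces and the second class particle in the scaling limit. arXiv:2112.06849.

\bibitem{SSS} K. Saito, M. Sasada and H. Suda. 5/6-superdiffusion of energy for coupled charged harmonic oscillators in a magnetic field. \emph{Comm. Math. Phys.} 372 (2019).

\bibitem{Sp} H. Spohn. Nonlinear fluctuating hydrodynamics for anharmonic chains. \emph{J. Stat. Phys.} 154 (2014). arXiv:1305.6412.

\bibitem{SS} H. Spohn and G. Stoltz. Nonlinear fluctuating hydrodynamics in one dimension: the case of two conserved fields. \emph{J. Stat. Phys.} 160 (2015). arXiv:1410.7896.

\bibitem{Wu} X. Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.

\end{thebibliography}

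\end{document}
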